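\documentclass[DIV=14]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\addtokomafont{disposition}{\rmfamily}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\BDiff}{\mathrm{BDiff}}\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}\newcommand{\MC}{\mathrm{MC}}
\newcommand{\GC}{\mathsf{GC}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\fr}{\mathrm{fr}}\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
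\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sC}{\mathsf C}\newcommand{\sG}{\mathsf G}\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}\newcommand{\sV}{\mathsf V}\newcommand{\sW}{\mathsf W}
\DeclareMathOperator*{\holim}{holim}

\title{\textsc{diffeomorphism groups of solid tori\\ and graph homology}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textsc{abstract.} For even $d\ge6$ we determine the rational homotopy groups of $\BDiff_\partial(S^1\times D^{d-1})$ in every degree. They consist of a $4$-periodic family from $L$-theory and two copies of the homology of Kontsevich's graph complex, with each graph carrying an integral cohomology class. Lobo Fernandes and Mu\~noz-Ech\'aniz had computed them through degree $d-3$.

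The argument also treats $D^d$, homeomorphisms of solid tori, and long knots of codimension $2$. For odd $d\ge9$ we show that the description by algebraic $K$-theory persists through degree $d-4$. This is sharp, and it corrects a statement of those authors.
\end{abstract}

\tableofcontents

\section{Introduction}

Surgery and algebraic $K$-theory describe the rational homotopy groups $\pi_*^\Q\BDiff_\partial(M)$ of a compact smooth $d$-manifold in degrees below roughly $d/3$. To go further one can follow Weiss \cite{Dalian} and add many copies of $S^n\times S^n$ to $M$. Diffeomorphisms of the enlarged manifold are understood by work of Galatius and Randal-Williams, and they differ from those of $M$ by a space of self-embeddings. This method has been applied to discs \cite{KRW,KrRW} and to solid tori \cite{BRW,FM}. In those works the embedding space is computed degree by degree, which limits the range in which the answer is complete.

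In this paper we give a model for the whole embedding space when $d$ is even, and compute its stable homology. This removes the restriction on the degree.

\subsection{Diffeomorphisms of solid tori}

Let $d$ be even and let $\pi$ be $\Z$ or the trivial group. The complex $\GC_d^\pi$ is spanned over $\Q$ by isomorphism classes of triples $(G,o,\varphi)$. Here $G$ is a finite connected graph whose vertices are at least trivalent, with loops and multiple edges allowed; $o$ is an ordering of the edges, and reordering multiplies the triple by the sign of the permutation; and $\varphi\in H^1(G;\pi)$. A graph with $e$ edges and $v$ vertices has degree $(d-1)e-dv$. The differential is the sum over all ways of splitting a vertex into two vertices joined by a new first edge, with $\varphi$ pulled back along the collapse of that edge. For trivial $\pi$ this is Kontsevich's complex $\GC_d$. We have $\GC_d^\Z=\GC_d\oplus\overline\GC{}_d^\Z$, where the second summand is spanned by the triples with $\varphi\ne0$.

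\begin{mainthm}\label{A}
For even $d\ge6$ and every $k\ge1$,
\[
\pi_k^\Q\BDiff_\partial(S^1\times D^{d-1})\cong H_k(\GC_d^\Z)\oplus H_{k-1}(\GC_d^\Z)\oplus
\begin{cases}\Q&\text{if }k\ge d-1\text{ and }k\equiv d-1,d\pmod 4,\\0&\text{otherwise.}\end{cases}
\]
\end{mainthm}

Graph homology is not known in closed form, but the following is easy to extract.

\begin{maincor}\label{B}
Let $d\ge6$ be even and write $\pi_k=\pi_k^\Q\BDiff_\partial(S^1\times D^{d-1})$.
\begin{enumerate}
\item[(i)] For every $r\ge1$, the groups $\pi_{r(d-3)}$ and $\pi_{r(d-3)+1}$ are infinite-dimensional.
\item[(ii)] If $k\notin\{d-3,d-2\}$ and $k$ lies in none of the intervals $[r(d-3),r(d-1)]$ with $r\ge2$, then $\pi_k$ is the last summand in Theorem~\ref{A}.
\end{enumerate}
In particular, $\pi_k$ is explicitly known for all $k\le 2d-5$.
\end{maincor}

\begin{rmk}[Relation to previous work]
Bustamante and Randal-Williams \cite{BRW} computed these groups in degrees up to about $d/2$. Lobo Fernandes and Mu\~noz-Ech\'aniz \cite[Thm.~A]{FM} reached degree $d-3$, where infinitely many classes had been found by Budney--Gabai \cite{BG} and Watanabe \cite{Wa}. Irikura \cite{Ir} recently used hairy graphs to construct infinite-dimensional rational homotopy groups of spaces of long knots of codimension $2$. These constructions give lower bounds. Theorem~\ref{A} accounts for all classes.
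\end{rmk}

\subsection{Discs, homeomorphisms and long knots}

The proof applies equally when the fundamental group is trivial.

\begin{mainthm}\label{C}
For even $d\ge6$ and every $k\ge1$,
\[
\pi_k^\Q\BDiff_\partial(D^d)\cong H_k(\GC_d)\oplus
\begin{cases}\Q&\text{if }k\ge d-1\text{ and }k\equiv d-1\pmod4,\\0&\text{otherwise.}\end{cases}
\]
\end{mainthm}

\begin{rmk}
Kupers and Randal-Williams \cite{KRW} proved this outside certain bands of degrees, and an answer of this shape was proposed by Randal-Williams \cite{RW}. We recall that Krannich and Kupers have announced work on that proposal. We have not seen a written account and claim no priority over it.
\end{rmk}

\begin{maincor}\label{D}
For even $d\ge6$ and $k\ge2$,
\begin{align*}
\pi_k^\Q\mathrm{BHomeo}_\partial(S^1\times D^{d-1})&\cong H_k(\overline\GC{}_d^\Z)\oplus H_{k-1}(\overline\GC{}_d^\Z),\\
\pi_k^\Q\Emb_\partial(D^{d-2},D^d)&\cong H_k(\overline\GC{}_d^\Z)\oplus H_{k-1}(\GC_d^\Z)\oplus
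\begin{cases}\Q&\text{if }k\ge d\text{ and }k\equiv d\pmod4,\\0&\text{otherwise,}\end{cases}
\end{align*}
where the space of long knots is based at the unknot.
\end{maincor}

\subsection{Odd dimensions}

One would like Theorem~\ref{A} to have a counterpart for odd $d$, and here we fall short. We obtain only the following.

\begin{mainthm}\label{E}
For odd $d\ge9$ and $2\le k\le d-4$, we have
$\pi_k^\Q\BDiff_\partial(S^1\times D^{d-1})\cong K_{k+1}(\Z[\Z])\otimes\Q$.
\end{mainthm}

The range is sharp, as $\pi^\Q_{d-3}$ is infinite-dimensional by \cite{BG,Wa}. For $k\le d-5$ the statement is in \cite[Thm.~A]{FM}.

\begin{rmk}\label{correction}
That theorem also asserts that $\pi^\Q_{d-4}$ is infinite-dimensional for odd $d$, which is incompatible with Theorem~\ref{E}. The classes in question are built from $\pi^\Q_{n-1}$ of a space of self-embeddings in dimension $2n=d-1$. This group is found to be infinite-dimensional in \cite[\S4.5]{FM}, whereas it vanishes by Corollary~\ref{conn} below.

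Two steps there do not appear to be valid. In \cite[\S4.4.2]{FM}, the lift of a family of self-maps to a finite cyclic cover is written as a sum of translates of a family supported on one sheet. This fails for the family given by the derivation $a\mapsto[a,tb]$, whose lift mixes the sheets. In \cite[\S5.5]{FM}, coinvariants of a mapping class group are replaced by those of $\GL_g(\Z)$, but the unipotent radical kills the pairing used there. The value $d-5$ given for the rational pseudoisotopy stable range depends on the same computation, and we do not use it. The even-dimensional case of \cite[Thm.~A]{FM} agrees with Theorem~\ref{A}.
\end{rmk}

\subsection{Strategy of the proof}

Let $X_g$ be the solid torus with $g$ copies of $S^n\times S^n$ added, where $d=2n$. As in \cite{BRW,FM}, we must compute the stable homology of the classifying space $\cE_g$ of framed self-embeddings of $X_g$. By embedding calculus, these embeddings are the endomorphisms of the configuration spaces of $X_g$, viewed as a module over the little discs operad.

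We build a family of such modules out of graphs whose edges are labelled by $\Q[\pi]$. An obstruction argument shows that the configuration spaces of $X_g$ map to this family in an essentially unique way. This identifies $\cE_g$ rationally with the classifying space of a Lie algebra of graphs with at least one hair, extended by a unitary group. If graphs without hairs are adjoined, the stable homology reduces to that of the unitary group, because an edge cancels against a contracted pair of hairs. So the graphs without hairs are what remains.

Much of this has a simply connected precedent. The graph models come from \cite{LV,CW,FTW,Wi}, and their relation to embedding calculus is discussed in \cite{NW}. Graph homology arises from Lie algebra homology and invariant theory in \cite{BM}, following Kontsevich, and the cancellation of edges is used in \cite{FNW,KRW2}. Group ring labels on graphs are used in \cite{Wa}, and go back to finite type invariants of knots.

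\medskip\noindent\textbf{Structure of the paper.} Section~\ref{s2} collects the geometric input and defines the graph complexes. Section~\ref{s3} treats twisted homology of unitary groups. Section~\ref{s4} constructs the model and computes its homology. Section~\ref{s5} contains the extra step for odd dimensions, and Section~\ref{s6} proves the results stated above.

\section{Preliminaries}\label{s2}

Throughout, $d=2n\ge6$, except in the proof of Theorem~\ref{E}. Homology is rational and $\otimes$ is taken over $\Q$. A subscript $\infty$ denotes the homotopy colimit over $g$. For a chain complex $C$, the shift $C[1]$ raises degrees, and $K(C)$ is the Eilenberg--MacLane space with homotopy groups $H_*(C)$.

\subsection{The Weiss fibre sequence}

Let $M=S^1\times D^{d-1}$ and $\pi=\Z$, or $M=D^d$ and $\pi=1$. Put $R=\Q[\pi]$, with the involution that inverts group elements. Let $X_g$ be the boundary connected sum of $M$ with $g$ punctured copies of $S^n\times S^n$. Let $\partial_0\subset\partial X_g$ be half of the boundary, namely $S^1\times D^{d-2}$ or $D^{d-1}$. Then $X_g$ is a collar on $\partial_0$ with $2g$ handles of index $n$ attached.

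The module $H=\pi_n(X_g)\otimes\Q$ is free over $R$. It carries the $(-1)^n$-hermitian intersection form $\lambda\colon H\otimes H\to R$, which identifies $H$ with the module $H^\vee$ of conjugate-linear maps $H\to R$.

Frame $X_g$ by the product framing on $M$ and the standard framing on the other summands.\footnote{The framing in \cite{BRW,FM} may differ from this one by a map $X_g\to S^1\to\SO(d)$. Since $\Map_{\partial_0}(X_g,S^1)$ is contractible, twisting by it identifies the framed moduli spaces.} Let $\cE_g$ be the classifying space of the monoid of framed self-embeddings of $X_g$ that fix $\partial_0$ and are isotopic to diffeomorphisms fixing the boundary. We use three known facts.

\begin{enumerate}
\item[(W1)] The component of our framing in $\BDiff^\fr_\partial(X_\infty)$ has the homology of a component of $\Omega^\infty\Sigma^{-d}\Sigma^\infty B\pi_+$ \cite{GRW}. It is therefore rationally acyclic.
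\item[(W2)] This component is the homotopy fibre of a map $\cE_\infty\to Q$, where $Q$ is a connected $H$-space and $\Omega Q$ is a union of components of $\BDiff^\fr_\partial(M)$. This is the delooped Weiss fibre sequence \cite{Ku,KRW,BRW}.
\item[(W3)] For $g\ge8$, the group $\pi_1\cE_g$ acts on $H$ with finite kernel. Call the image $\Gamma_g$. For $\pi=1$ it has finite index in $\mathrm O_{g,g}(\Z)$ or $\mathrm{Sp}_{2g}(\Z)$ \cite{KRW}. For $\pi=\Z$ it is normal in the automorphism group $U_g$ of the hyperbolic $(-1)^n$-quadratic form on $\Z[\pi]^{2g}$, and the quotient is a finite abelian group independent of $g$ (\cite[Cor.~5.8, Prop.~6.7]{BRW}; see \cite[\S3.1]{FM}).
\end{enumerate}

For $\pi=\Z$, (W3) is stated in the references for the stably framed version $\cS_g$ of $\cE_g$. The two have the same fundamental group, because the fibre $\Map_{\partial_0}(X_g,\mathrm O/\mathrm O(d))$ of $\cE_g\to\cS_g$ is $(n-1)$-connected.

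By (W1) and (W2), $\cE_\infty\to Q$ is a rational homology equivalence. The rational homotopy groups of a connected $H$-space are the primitives in its homology, so
\begin{equation}\label{prim}
\pi_k^\Q\BDiff^\fr_\partial(M)\cong\operatorname{Prim}H_{k+1}(\cE_\infty)\qquad(k\ge1).
\end{equation}

\subsection{Embedding calculus}

We work in the $\infty$-category of right $E_d$-modules in spaces, with Day convolution; see \cite{KK}. A framed $d$-manifold $N$ gives a module $E_N$, whose $k$-th space is the configuration space of $k$ ordered points in $N$. It is the factorisation homology over $N$ of the $E_d$-algebra $E_{\R^d}$.

Let $X$ be the union of the interiors of $X_g$ and $\partial_0$. Then $A=E_{\partial X\times\R}$ is an $E_2$-algebra. Stacking collars makes $E_X$ an $A$-module. The second multiplication gives a product $\cF\odot\cF'=A\otimes_{A\otimes A}(\cF\otimes\cF')$ of $A$-modules, which corresponds to placing two manifolds side by side on one collar. Thus $-\odot E_{X_1}$ induces the stabilisation $\cE_g\to\cE_{g+1}$.

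Let $\cU$ be the poset of open subsets of $X$ that are disjoint unions of a collar and finitely many open discs. For an $A$-module $\cF$ put $\cF(U)=\Map_A(E_U,\cF)$. This is equivalent to $\cF(k)$ if $U$ has $k$ discs. We use the following \cite{We,GW,GK,KK}.

\begin{enumerate}
\item[(E1)] $\Map_A(E_X,\cF)\simeq\holim_{U\in\cU}\cF(U)$. For each $h\ge0$, the pair $(X,\partial X)^h$ is the homotopy colimit of the pairs $(U,\partial X)^h$.
\item[(E2)] The monoid of framed self-embeddings of $X$ fixing $\partial X$ is equivalent to $\Map_A(E_X,E_X)$. This uses $n\le d-3$.
\item[(E3)] A based limit as in (E1) is the limit of a tower. Its $k$-th layer is a space of sections over a finite CW pair of dimension at most $kn$, with fibre the total homotopy fibre of the $k$-cube of maps forgetting discs. For $\cF=E_X$ and $k\ge2$, this total fibre is $(k-1)(d-2)$-connected.
\end{enumerate}

All our modules map to the commutative algebra $\Pi$ with $\Pi(k)=B\pi^k$. We describe a module by its homotopy fibres over $\Pi(k)$ together with their $\pi^k$-actions, and use the same symbol for both. So $E_X(k)$ now means the universal cover of the configuration space. As $\Map_A(E_X,\Pi)\simeq\Map_\partial(X,B\pi)$ is contractible, (E1) also holds for these fibres.

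\subsection{Labelled graphs}\label{graphs}

A \emph{hair} of a graph is an unpaired half-edge. We label each hair by an element of $H$ and each oriented edge by an element of $R$. Labels are $\Q$-multilinear, and reversing an edge conjugates its label. Each vertex determines an action of $\pi$, which multiplies the labels of the hairs and outgoing edges at that vertex.

Vertices are \emph{external} or \emph{internal}. An internal vertex must be at least trivalent, counting hairs, and we take coinvariants for its $\pi$-action. Edges have degree $d-1$, hairs have degree $n$, and internal vertices have degree $-d$. Signs follow the Koszul rule. Loops are allowed with any label.

Let $\sG_H(k)$ be spanned by the graphs with external vertices $1,\dots,k$ in which every component contains an external vertex. It has a $\pi^k$-action. The differential $\delta$ sums over the ways of splitting a new internal vertex off a vertex, joined to it by an edge labelled $1$, subject to the valence condition. It is the transpose of edge contraction. The graphs with no hairs, no loops and trivial labels form Kontsevich's operad $\mathsf{Graphs}_d$. There are three further structures.

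\begin{enumerate}
\item[(G1)] Deleting the external vertices cuts a graph into pieces. Here an edge between external vertices, or a hair at one, counts as a piece. Let $\sL(k)$ be spanned by the graphs with one piece. Then $\sG_H(k)$ is the cofree conilpotent cocommutative coalgebra on $\sL(k)$, and $\delta$ is a coderivation.
\item[(G2)] $\sG_H$ is a right $\mathsf{Graphs}_d$-module in dg coalgebras. One inserts a graph at an external vertex and reattaches the half-edges there to the inserted vertices in all ways. Inserting the empty graph deletes an isolated vertex and gives zero otherwise.
\item[(G3)] Disjoint union gives maps $\sG_H(k)\otimes\sG_{H'}(l)\to\sG_{H\oplus H'}(k+l)$ of dg coalgebras, compatible with (G2).
\end{enumerate}

These are checked as for $\mathsf{Graphs}_d$ itself \cite{LV,CW}. The check treats a hair like any other half-edge and commutes with the actions at the vertices. The only cancellation occurs in the Leibniz rule for (G2), between the two terms that subdivide an inserted edge from its two ends.

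The \emph{size} of a graph is three times the number of edges plus the number of hairs. It is additive under (G2) and (G3), and $\delta$ raises it. Write $\sL_s(k)$ for the part of size $s$. Detaching a piece from the external vertices leaves a graph with $h\ge1$ free \emph{legs}. Let $\sC_{s,h}$ be the $\pi\wr\Sigma_h$-module spanned by the detached pieces of size $s$ with $h$ numbered legs. For example, $\sC_{1,1}=H[n]$ is the bare hair and $\sC_{3,2}=R[d-1]$ is the bare edge. Then
\begin{equation}\label{Ls}
\sL_s(k)=\bigoplus_h\sC_{s,h}\otimes_{\pi\wr\Sigma_h}(R^k)^{\otimes h}.
\end{equation}
We define
\begin{equation}\label{hs}
\fh=\bigoplus_{s\ge2}\fh_s,\qquad \fh_s=\bigoplus_h\sC_{s,h}\otimes_{\pi\wr\Sigma_h}(H^\vee[-n])^{\otimes h},
\end{equation}
and call a leg labelled by $H^\vee$ an \emph{input}.

An element $\gamma\in\fh$ acts on $\sG_H(k)$ by gluing its inputs to distinct hairs in all ways. Gluing $\xi\in H^\vee$ to $y\in H$ makes an edge labelled $\xi(y)$. This operator is a coderivation. It commutes with $\pi^k$, with (G2), and with disjoint union with graphs in $\sG_0$. Its commutator with $\delta$ is the operator given by splitting the vertices of $\gamma$. In the commutator of two such operators, only the terms gluing an input of one to a hair of the other survive. These formulas make $\fh$ a dg Lie algebra acting on $\sG_H$.

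If $\gamma$ has size $s$ and $h$ inputs, its operator raises size by $s-h>0$. Its values have size at least $s$, with equality only on a union of $h$ bare hairs. A bracket in $\fh$ has greater size than either argument.

The elements of $\fh$ without vertices, which we call \emph{lines}, have degree $-1$. They are the $(-1)^n$-hermitian forms on $H$, and they act by joining two hairs. Now consider an element with $v\ge1$ vertices, $e$ edges between vertices, and $p$ half-edges at vertices. Since $p\ge3v$ and $e\ge v-1$, its degree is at least
\begin{equation}\label{deg}
(n-1)p+e-2nv\ \ge\ (n-2)v-1\ \ge\ 0.
\end{equation}
So size is bounded in each degree, $\fh$ vanishes below degree $-1$, and $\fh_{-1}$ consists of the lines. Likewise $\sL(k)$ lies in degrees at least $n$.

\subsection{Realisation}

Let $\Omega_\bullet$ denote the polynomial forms on simplices. For a cofree dg coalgebra on generators $\sL$ of degree at least $2$, its \emph{realisation} is the simplicial set of degree zero elements $m\in\sL\otimes\Omega_\bullet$ such that $\exp(m)$ is a cycle. This is a simply connected rational space with homotopy groups $H_*(\sL)$. Its rational chains are naturally equivalent to the coalgebra.

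Similarly, a complete dg Lie algebra $\mathfrak a$ has a space $\MC(\mathfrak a)$ of Maurer--Cartan elements in $\mathfrak a\otimes\Omega_\bullet$. Its group $\pi_j$ at $\mu$ is $H_{j-1}$ of $\mathfrak a$ with the differential twisted by $\mu$. Both constructions preserve products and take surjections to Kan fibrations \cite{Be}.

Let $\cG$ be the realisation of $\mathsf{Graphs}_d$. The graphs without edges give a map $\mathrm{Com}\to\cG$. By formality \cite{LV,FW}, there is a map of unital operads $\phi\colon E_d\to\cG$ that is a rationalisation in each arity. By \cite{FTW}, the space of maps $E_m\to\cG$ is connected when $d-m\ge3$. In particular, the restriction of $\phi$ to $E_3$ factors through $\mathrm{Com}$ up to homotopy.

\section{Mapping class groups and their homology}\label{s3}

For a finite set $S$, let $\mathsf P(S)$ be the sum, over the perfect matchings of $S$, of a tensor product with one factor $R$ for each pair. Contracting with $\lambda$ defines $c\colon H^{\otimes S}\to\mathsf P(S)$.

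Section~\ref{s5} needs a second family of groups when $\pi=\Z$. Let $J\subset H$ be the standard Lagrangian. The isometries of $H$ that fix $J$ pointwise form a $\Q$-vector space $N$, which is a natural summand of $(J\otimes J)_\pi$. We call compatible subgroups $P_g\subset\Gamma_g$ \emph{parabolic} if they preserve $J$, their image in $\GL(J)$ is $\GL_g(\Z[\pi])$, and $P_g\cap N$ spans $N$.

\begin{prop}\label{twisted}
Let $G_g$ be $\Gamma_g$ or a parabolic family $P_g$. Then $c$ induces an isomorphism
\[H_*(G_\infty;H^{\otimes S})\cong H_*(G_\infty)\otimes\mathsf P(S).\]
For $\pi=\Z$ we have $H_*(\Gamma_\infty)\cong H_*(U_\infty)$ and $H_*(P_\infty)\cong H_*(\GL_\infty(\Z[\pi]))$.
\end{prop}

\begin{proof}
For $\pi=1$ this is Borel's stable vanishing theorem \cite{Bo} together with classical invariant theory. Let $\pi=\Z$.

\emph{The group $U_\infty$.} Let $q(W)$ be the group of $(-1)^n$-quadratic forms on a finitely generated projective $\Z[\pi]$-module $W$. For a polynomial functor $F$ from such modules to $\Q$-vector spaces, Djament \cite{Dj} proves that
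\[H_*(U_\infty;F)\cong H_*(U_\infty)\otimes\Tor_*(\Q[q],F).\]
Here $\Tor$ is taken over the category of such modules, and the map to $\Tor_0$ is induced by $y\mapsto[\text{hyperbolic form}]\otimes y$.

Take $F(W)=(W\otimes\Q)^{\otimes S}$. By the sum--diagonal adjunction we may use a separate variable $W_i$ for each $i\in S$. Then $\Q[q(\bigoplus W_i)]$ is the tensor product of the functors $\Q[q(W_i)]$ and $\Q[\mathrm{Sesq}(W_i,W_j)]$, the latter given by sesquilinear forms. Split each factor into its constant and reduced parts. By Pirashvili's lemma, an additive functor has no $\Tor$ with a constant functor or with a tensor product of two reduced functors. So only the terms in which each variable occurs in exactly one reduced factor contribute.

A factor involving $q(W_i)$ contributes zero, since $-1$ acts trivially on it and by $-1$ on $W_i$. The functor $\mathrm{Sesq}(-,W_j)$ is representable, so a pair contributes $\Tor_*(W^\vee\otimes\Q,W\otimes\Q)$. This is MacLane homology with coefficients in $R\otimes R$, which rationally equals $HH_*(R;R\otimes R)=R$ \cite{PW}. Hence $\Tor_*(\Q[q],F)=\mathsf P(S)$ in degree $0$, and the map is $c$.

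\emph{The group $\Gamma_\infty$.} Any class in $H_*(\Gamma_\infty;H^{\otimes S})$ comes from a finite $g$. By (W3), each element of $U_\infty/\Gamma_\infty$ has a representative supported on later hyperbolic summands, and this fixes the class. The finite quotient thus acts trivially, and $\Gamma_\infty$ has the same twisted homology as $U_\infty$.

\emph{The group $P_\infty$.} Apply Djament's theorem and the computation above to $\Z[\pi]\times\Z[\pi]^{\mathrm{op}}$, a case due to Scorichenko. It shows that the stable homology of $\GL_g(\Z[\pi])$ with coefficients in $J^{\otimes a}\otimes(J^\vee)^{\otimes b}$ is the untwisted homology tensored with the span of the $\pi$-labelled bijections between the two kinds of factor.

The module $H^{\otimes S}$ is nilpotent over $N$. So we may replace $P_g$ by $N\rtimes\GL_g(\Z[\pi])$, and chains on $N$ by the Koszul complex $\Lambda^*N\otimes H^{\otimes S}$. Write $H=J\oplus J^\vee$. Both slots of a factor $N$ must be matched with copies of $J^\vee$ in $H^{\otimes S}$, and the copy of $\pi$ belonging to that factor acts freely on the labels. We obtain $H_*(\GL_\infty(\Z[\pi]))$ tensored with a sum over the perfect matchings of $S$. Each pair contributes a complex
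\[R\longrightarrow R\oplus R.\]
The source corresponds to $J^\vee\otimes N\otimes J^\vee$ and the target to $J\otimes J^\vee$ and $J^\vee\otimes J$. With both summands identified with $R$ by $\lambda$, the map is $1\mapsto(1,-1)$. So $\lambda$ identifies its homology with $R$.
\end{proof}

For $k\ge2$, the primitives in $H_k(\Gamma_\infty)$ are known \cite[Lem.~7.3]{BRW}, \cite{Bo}:
\begin{equation}\label{Ltheory}
\operatorname{Prim}H_k(\Gamma_\infty)\cong
\begin{cases}\Q&\text{if }k+d\equiv0\pmod4,\text{ or if }\pi=\Z\text{ and }k+d\equiv1\pmod4,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\sW(S)$ be the complex spanned by the partial matchings of $S$, with matched pairs labelled as edges and unmatched elements labelled as hairs. Its differential joins two hairs into an edge by $\lambda$, in all ways.

\begin{cor}\label{wick}
If $S\ne\emptyset$ and $G_g$ is as in Proposition~\ref{twisted}, then $H_*(G_\infty;\sW(S))=0$.
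\end{cor}

\begin{proof}
Apply $c$ to the hairs. This gives a chain map from $\sW(S)$ to a sum, over the perfect matchings of $S$, of tensor products of the complexes $R[d]\xrightarrow{\cong}R[d-1]$. The target is acyclic. By Proposition~\ref{twisted}, the map is an isomorphism on $G_\infty$-homology in each degree.
\end{proof}

\section{Self-embedding spaces of $X_g$}\label{s4}

\subsection{A family of modules}

Put $\cB=\MC(\fh)$. By \eqref{deg}, its vertices are the lines, and different lines lie in different components. Let $\cT(k)$ be the simplicial set of pairs $(\mu,m)$ in which $\mu\in\cB$, the element $m\in\sL(k)\otimes\Omega_\bullet$ has degree zero, and
\begin{equation}\label{mc}
(\delta+d_{\mathrm{dR}}+\mu)\exp(m)=0.
\end{equation}
The projection $\cT(k)\to\cB$ is a Kan fibration. Its fibre $\cM^\mu(k)$ over a line $\mu$ is the realisation of $(\sG_H(k),\delta+\mu)$.

By (G2) and $\phi$, the spaces $\cT(k)$ form a right $E_d$-module. The case $H=0$ gives a commutative algebra $\cM_\emptyset$ by (G3), and $\cT$ is a module over it. The group $\GL(H)$ acts on $\cT\to\cB$, preserving this structure.

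\begin{lemma}\label{algebra}
There is a map of $E_2$-algebras $A\to\cM_\emptyset$ over $\Pi$. Hence $\cT$ is an $A$-module.
\end{lemma}

\begin{proof}
The map $\phi$ gives a map of $E_d$-algebras $E_{\R^d}\to\cG$ in right $E_d$-modules. Since $\phi|_{E_3}$ factors through $\mathrm{Com}$, the underlying $E_3$-algebra of $\cG$ comes from the commutative product by disjoint union. For $\pi=1$ we have $A=E_{\R^d}$, and we compose with the inclusion $\cG\to\cM_\emptyset$.

For $\pi=\Z$, factorisation homology gives a map of $E_2$-algebras
\[A=\int_{S^1}E_{\R^d}\longrightarrow\int_{S^1}\cG\simeq S^1\otimes\cG,\]
where the tensor is formed in commutative algebras \cite{AF}. Labelling all edges by $1$ maps $\cG(k)$ to the part of $\cM_\emptyset(k)$ fixed by the diagonal subgroup $\pi\subset\pi^k$. This gives maps $B\pi\times\cG(k)\to\cM_\emptyset(k)_{h\pi^k}$ that respect insertion and disjoint union. They form a $B\pi$-family of maps of commutative algebras, that is, a map $S^1\otimes\cG\to\cM_\emptyset$. A map to $\Pi$ is determined by its arity one part, and there the composite is the identity of $S^1=B\pi$.
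\end{proof}

Let $\cK(k)=K(H[n])^k$ be the realisation of $\sL_1(k)$. Sending $(\mu,m)$ to the size one part $m_1$ of $m$ defines a module map $\cT\to\cK$. By (E1), the space $\Map_A(E_X,\cK)$ is discrete and equals $H^n(X,\partial X;H)=\mathrm{End}_R(H)$. Let $x$ be the point corresponding to the identity. The next result is the main step.

\begin{prop}\label{unique}
The homotopy fibre $\cX$ of $\Map_A(E_X,\cT)\to\Map_A(E_X,\cK)$ over $x$ is contractible.
\end{prop}

\begin{proof}
Define $\cB_s$, $\cT_s$ and $\cX_s$ in the same way after dividing $\fh$ and $\sL(k)$ by the graphs of size greater than $s$. Then $\cT_1=\cK$, so $\cX_1$ is contractible. Also $\cX=\holim_s\cX_s$. Suppose that $s\ge2$ and that $\cX_{s-1}$ is contractible.

\emph{The obstruction map.} Let $\cT'$ be the module of pairs $(\mu,m)$, taken modulo size greater than $s$, in which $\mu\in\cB_s$ and \eqref{mc} holds modulo size at least $s$. Forgetting the size $s$ part of $m$ is a trivial fibration $\cT'\to\cT_{s-1}\times_{\cB_{s-1}}\cB_s$.

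The left side of \eqref{mc} is now a cycle $o(\mu,m)$ of degree $-1$ in $\sL_s(k)\otimes\Omega_\bullet$. Such cycles form a module $\cZ$ with $\cZ(k)=K(\sL_s(k)[1])$. Since size is additive, $o\colon\cT'\to\cZ$ is a module map. It is a Kan fibration in each arity, and its fibre over zero is $\cT_s$.

The simplicial vector space $\MC(\fh_s)=K(\fh_s[1])$ acts on $\cT'$ by translating $\mu$. The size estimates of \S\ref{graphs} give
\begin{equation}\label{translate}
o(\mu+\beta,m)=o(\mu,m)+\beta(m_1).
\end{equation}
Here, if $\beta$ has $h$ inputs, $\beta(m_1)$ is its value on $m_1^h/h!$.

\emph{Reduction to a linear map.} The map $\cB_s\to\cB_{s-1}$ is a principal $\MC(\fh_s)$-fibration. It is surjective, because $\fh$ vanishes in degree $-2$. The poset $\cU$ is weakly contractible by (E1) with $h=0$. So the fibre $\cX'$ of $\Map_A(E_X,\cT')$ over $x$ is $\cX_{s-1}\times_{\cB_{s-1}}\cB_s$, which is a torsor for $\MC(\fh_s)$ up to homotopy.

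Now $\cX_s$ is the homotopy fibre over zero of $o\colon\cX'\to\Map_A(E_X,\cZ)$. By \eqref{translate}, this map is a translate of
\begin{equation}\label{linear}
K(\fh_s[1])\longrightarrow\Map_A(E_X,\cZ),\qquad\beta\longmapsto\beta(x).
\end{equation}
It suffices to show that \eqref{linear} is an equivalence.

\emph{The linear map.} Inserting or adjoining a graph with an edge raises size. So $\cG$ and $\cM_\emptyset$ act on $\cZ$ only through the edgeless graphs. This means that $R^k$ in \eqref{Ls}, as a functor of $U\in\cU$, is the complex $C^*(U,\partial X;R)$ of cochains with local coefficients. Thus
\[\cZ(U)\simeq K\Bigl(\bigoplus_hC^*\bigl((U,\partial X)^h;\sC_{s,h}\bigr)^{\Sigma_h}[1]\Bigr).\]
The sum is finite. By (E1), the limit over $\cU$ is the same expression with $X$ in place of $U$. The pair $(X,\partial X)$ has finitely many cells, all of dimension $n$, and $C^*(X,\partial X;R)\simeq H^\vee[-n]$. Comparing with \eqref{hs}, we get $\Map_A(E_X,\cZ)\simeq K(\fh_s[1])$.

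An element $\beta$ with $h$ inputs defines a $\pi^h$-linear map $H^{\otimes h}\to\sC_{s,h}$. The class $\beta(x)$ is the image of the cross product $x^{\times h}/h!$ under this change of coefficients, since multiplication in $\Omega_\bullet$ computes cup products. As $x$ is the identity element of $H^\vee\otimes_\pi H$, that image is $\beta$. So \eqref{linear} is the identity on homotopy groups.
\end{proof}

\subsection{Comparison with configuration spaces}

A point of $\cX$ gives a line $\mu$ and a module map $f\colon E_X\to\cM^\mu$ lifting $x$. Write $e_{jk}^t$ for the edge between external vertices $j$ and $k$ with label $t\in\pi$, and $y_k$ for the hair $y\in H$ at vertex $k$.

\begin{lemma}\label{rational}
Each map $f\colon E_X(k)\to\cM^\mu(k)$ is a rational equivalence, and $\mu$ is a non-zero rational multiple of $\lambda$.
\end{lemma}

\begin{proof}
We use induction on $k$ and compare the fibres of the maps forgetting the $k$-th point. Both forgetful maps have sections. The geometric fibre is the universal cover of $X$ with $k-1$ orbits of points removed. Its reduced homology is $H[n]\oplus R^{k-1}[d-1]$, where the second summand is spanned by small spheres $\tau_{jk}^t$ around the missing points.

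The algebraic fibre is the realisation of the subcoalgebra $\sK\subset\sG_H(k)$ of graphs all of whose pieces meet vertex $k$. We compute its homology as in \cite{LV}. Write $\sK=\sK_0\oplus\sK_1\oplus\sK_2$, where:
\begin{itemize}
\item $\sK_0$ is spanned by the edgeless graph without hairs, the hairs $y_k$, and the edges $e_{jk}^t$ with $j<k$;
\item in $\sK_1$, vertex $k$ is univalent and joined to an internal vertex;
\item in $\sK_2$, vertex $k$ has valence at least $2$.
\end{itemize}
The differential vanishes on $\sK_0$ and preserves $\sK_1$. Its component $\sK_2\to\sK_1$ moves all half-edges at $k$ to a new internal vertex. This is a bijection: the inverse uses the action at the internal vertex to make the label of the edge $1$, and contracts it. Hence $H_*(\sK)=\sK_0$.

Since $f$ lifts $x$, it sends $y\in H$ to $y_k$. The sphere $\tau_{jk}^1$ arises by inserting $E_d(2)\simeq S^{d-1}$ at the $j$-th point. So $f$ sends it to $ce_{jk}^1$, where $c\ne0$ depends only on $\phi$. By equivariance, $f(\tau_{jk}^t)=ce_{jk}^t$. Thus $f$ is a rational homology equivalence on the fibres. All the spaces are simply connected, so the first claim follows.

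For $y,z\in\pi_n(X)$, the product map from $S^n\times S^n$ to the square of the universal cover meets the translates of the diagonal in the points counted by $\lambda(y,z)$. Removing small discs around them shows that the Whitehead product $[y_1,z_2]$ in $E_X(2)$ is $\pm\tau_{12}^{\lambda(y,z)}$, with a fixed sign. In $\cM^\mu(2)$ the same product is $\pm e_{12}^{\mu(y,z)}$. Hence $\mu=\pm c\lambda$.
\end{proof}

Rescaling $\lambda$ affects nothing below, so we assume $\mu=\lambda$.

\begin{lemma}\label{limits}
The map $f_*\colon\Map_A(E_X,E_X)\to\Map_A(E_X,\cM^\lambda)$, based at the identity, is an isomorphism on $\pi_j^\Q$ for $j\ge1$.
\end{lemma}

\begin{proof}
Use the base points to regard $U\mapsto E_X(U)$ and $U\mapsto\cM^\lambda(U)$ as diagrams of based simply connected spaces. Their Postnikov towers are towers of principal fibrations of diagrams. The fibres are $K(\mathsf A_i[i])$ and $K(\mathsf A_i\otimes\Q[i])$, where $\mathsf A_i(U)=\pi_iE_X(U)$.

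The cubes of forgetful maps are split. So the $k$-th cross-effect of $\mathsf A_i$ is $\pi_i$ of the total fibre in (E3), and it vanishes for $k>r_i:=1+i/(d-2)$. By (E3), the groups $\lim^p\mathsf A_i$ are therefore assembled from the cohomology of finitely many finite CW pairs of dimension at most $r_in$. Hence they commute with $\otimes\,\Q$ and vanish for $p>r_in$.

Since $d-2>n$, we have $i-r_in\to\infty$. So only finitely many stages affect a given homotopy group of the limits, and we can apply the five lemma stage by stage. This includes $j=1$: the fibrations are principal, so the fundamental groups are nilpotent and the boundary maps to $\pi_0$ of the fibres are homomorphisms.
\end{proof}

\subsection{The model}

Consider graphs with internal vertices only and at least one vertex in each component. On them, $\delta+\lambda$ is a differential operator of order two with respect to disjoint union. It is thus the Chevalley--Eilenberg differential of a dg Lie algebra structure on the connected graphs, shifted down by one. The bracket joins a hair of one graph to a hair of the other. The graphs without hairs form a central ideal. Let $\fg$ be the quotient by this ideal.

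Before the shift, a graph with $v$ vertices, $p$ half-edges and $q$ hairs has degree
\begin{equation}\label{deg2}
(n-\tfrac12)p+\tfrac q2-2nv\ \ge\ (n-\tfrac32)v+\tfrac q2.
\end{equation}
So $\fg$ lies in positive degrees. Let $\cB^\lambda\subset\cB$ be the component of $\lambda$.

\begin{lemma}\label{poincare}
There is a $\Gamma_g$-equivariant equivalence $\MC(\fg)\to\cB^\lambda$, compatible with stabilisation.
\end{lemma}

\begin{proof}
Let $\fh'\subset\fh$ be spanned by the graphs with a vertex, and give it the differential $\delta+[\lambda,-]$. Translation by $\lambda$ identifies $\MC(\fh')$ with $\cB^\lambda$. For $\gamma\in\fg$, let $\xi_\gamma\in\fh'$ be the sum over the ways of replacing one hair $y$ of $\gamma$ by the input $\lambda(y,-)$.

To see that $\xi$ is a map of dg Lie algebras, temporarily allow components without external vertices. Let $m_\gamma$ be disjoint union with $\gamma$, and put $D=\delta+\lambda$. Then $[D,m_\gamma]=m_{D\gamma}+\xi_\gamma$ and $[\xi_\gamma,m_{\gamma'}]=\pm m_{[\gamma,\gamma']}$. Applying $[D,-]$ to these identities gives compatibility with the differential and the bracket.

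Filter the mapping cone of $\xi$ by the number of vertices plus the number of edges between vertices. On the associated graded, the differential only turns a hair into an input. For a fixed graph with $a\ge1$ unpaired half-edges, we get a module tensored over $\pi\wr\Sigma_a$ with the $a$-th tensor power of the complex $H\xrightarrow{\cong}H^\vee$. This is contractible. The filtration is finite in each degree, so $\xi$ is a quasi-isomorphism.
\end{proof}

\begin{thm}\label{model}
For $g\ge8$ there are maps $\cE_g\to\MC(\fg)_{h\Gamma_g}$, compatible with stabilisation up to homotopy. They induce $\pi_1\cE_g\to\Gamma_g$ on fundamental groups and isomorphisms on $\pi_j^\Q$ for $j\ge2$.
\end{thm}

\begin{proof}
Let $\cX_\Gamma\subset\Map_A(E_X,\cT)$ be the part lying over $\Gamma_g\subset\mathrm{End}_R(H)$. It has commuting actions of $\Gamma_g$, through the target, and of $\Omega\cE_g$, through the source. By Proposition~\ref{unique}, $(\cX_\Gamma)_{h\Gamma_g}$ is contractible. The projection $\cX_\Gamma\to\cB^\lambda$ is $\Gamma_g$-equivariant and $\Omega\cE_g$-invariant. Taking homotopy orbits and using Lemma~\ref{poincare}, we obtain
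\[\cE_g\simeq(\cX_\Gamma)_{h(\Gamma_g\times\Omega\cE_g)}\longrightarrow(\cB^\lambda)_{h\Gamma_g}\simeq\MC(\fg)_{h\Gamma_g}.\]
The space $\MC(\fg)$ is simply connected, and the map on fundamental groups is the action on $H$.

The fibre of $\cX\to\cB^\lambda$ is the part of $\Map_A(E_X,\cM^\lambda)$ over $x$. Since $\cX$ is contractible, this fibre is $\Omega\cB^\lambda$. Under this identification and (E2), our map is given on $\pi_j$, for $j\ge2$, by the map $f_*$ on $\pi_{j-1}$. Now apply Lemma~\ref{limits}.

For stabilisation, fix a map $f_1\colon E_{X_1}\to\cM^{\lambda_1}$ as above for $g=1$. Disjoint union is bilinear over $\cM_\emptyset$. By Lemma~\ref{algebra} it therefore gives a map from $\cT\odot\cM^{\lambda_1}$ to the module $\cT$ for $g+1$, covering $\mu\mapsto\mu+\lambda_1$. Then $f\mapsto f\odot f_1$ is an equivariant map between the spaces $\cX_\Gamma$ for $g$ and $g+1$. It induces the required homotopy.
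\end{proof}

\begin{cor}\label{conn}
For $g\ge8$, the universal covers of $\cE_g$ and $\cS_g$ are rationally $(n-1)$-connected.
\end{cor}

\begin{proof}
By \eqref{deg2}, the only graph in $\fg[1]$ of degree less than $n$ is a vertex with one loop and one hair. Let the labels be $r\in R$ and a standard basis element $z\in H$. Choose a hyperbolic pair $a,b$ orthogonal to $z$. The graph is then, up to sign, the boundary of the vertex with hairs $ra,b,z$. The statement for $\cS_g$ follows because $\cE_g\to\cS_g$ has $(n-1)$-connected fibre.
\end{proof}

\subsection{Homology of embedding spaces of $X_g$}

Put $\sV=\GC_d^\pi\otimes H_*(\pi)$.

\begin{thm}\label{homology}
Let $G_g$ be $\Gamma_g$ or a parabolic family. There is a rational homology equivalence
\[\MC(\fg_\infty)_{hG_\infty}\longrightarrow BG_\infty\times K(\sV[1]),\]
compatible with the inclusion of a parabolic family in $\Gamma_g$.
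\end{thm}

\begin{proof}
We define a dg Lie algebra $\hat\fg$ from all connected graphs with internal vertices only, with or without hairs. This time we do not take coinvariants at the vertices. For a graph with vertex set $V$, we use the normalised bar complex of $\pi^V$ with coefficients in the module of labellings. Splitting a vertex uses the diagonal $\pi\to\pi\times\pi$, and joining two graphs uses the shuffle product. The diagonal is coassociative and cocommutative, and the shuffle product is natural, associative and commutative. So the identities of a dg Lie algebra still hold. The graphs without hairs form a central ideal $\hat\sV[-1]$.

\emph{The quotient and the ideal.} If a connected graph has a hair, then $\pi^V$ acts freely on a basis of its labellings. So $\hat\fg/\hat\sV[-1]\to\fg$ is a quasi-isomorphism.

If a connected graph $G$ has no hair, the orbits of basic labellings are the elements of $H^1(G;\pi)$, and each stabiliser is the diagonal copy of $\pi$. Its bar complex therefore has homology $\Q[H^1(G;\pi)]\otimes H_*(\pi)$. This identification is realised by a chain map $\hat\sV\to\sV$. In bar degree $0$, pass to coinvariants. In bar degree $1$, when $\pi=\Z$, send $[a]\otimes l$ to $\alpha(a)[l]$, where
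\[\alpha(a)=\frac{\sum_{u\in V}(\operatorname{val}(u)-2)\,a_u}{\sum_{u\in V}(\operatorname{val}(u)-2)}.\]
In higher bar degrees take zero. This commutes with $\delta$, since $\operatorname{val}-2$ is additive under splitting. So $\hat\sV\simeq\sV$.

The central extension now gives a principal fibration
\begin{equation}\label{central}
\MC(\hat\fg)_{hG_g}\longrightarrow\MC(\fg)_{hG_g}\longrightarrow K(\sV[1]),
\end{equation}
natural in $g$ and in the group.

\emph{The cancellation.} By the Eilenberg--Zilber theorem, the Chevalley--Eilenberg complex of $\hat\fg$ is quasi-isomorphic to the complex of all graphs, possibly disconnected, with the bar complexes of the groups $\pi^V$. Filter it by the number of vertices. This filtration is finite in each degree by \eqref{deg2}, and $\delta$ vanishes on the associated graded.

The remaining differential preserves the vertex set $V$ and the set $S$ of half-edges. For fixed $S\to V$ it gives, up to a shift, the coinvariants of a finite group acting on $C_*(\pi^V;\sW(S))$. The actions of $G_g$ and $\pi^V$ commute. So by Corollary~\ref{wick}, the $G_\infty$-homology of this complex vanishes unless $S$ is empty. Only the empty graph survives, and $\MC(\hat\fg_\infty)_{hG_\infty}\to BG_\infty$ is a rational homology equivalence.

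Finally, combine the projection to $BG_\infty$ with the second map in \eqref{central}. The result is a map over $K(\sV[1])$, and we have just shown that it is a rational homology equivalence on fibres. The Serre spectral sequence finishes the proof.
\end{proof}

The kernel in (W3) is finite, so the map in Theorem~\ref{model} is a rational homology equivalence. Together with \eqref{prim} and Theorem~\ref{homology}, this gives the following.

\begin{cor}\label{framed}
For $k\ge1$, $\ \pi_k^\Q\BDiff_\partial^\fr(M)\cong\operatorname{Prim}H_{k+1}(\Gamma_\infty)\oplus H_k(\sV)$.
\end{cor}

\section{Self-embedding spaces of $(Y_g;X_g)$}\label{s5}

In this section $n\ge4$ and $M=S^1\times D^{2n-1}$. Let $Y_g$ be the boundary connected sum of $S^1\times D^{2n}$ with $g$ copies of $S^n\times D^{n+1}$, so that $X_g\subset\partial Y_g$. Put $H_Y=\pi_n(Y_g)\otimes\Q=H/J$. Let $\cY_g$ be the classifying space of stably framed self-embeddings of the pair $(Y_g;X_g)$, as in \cite[\S2.1]{FM}. Restriction gives a map $\cY_g\to\cS_g$. Let $\mathrm{BC}(M)$ be the classifying space of concordances. We take the following from \cite{FM}; none of it depends on the steps discussed in Remark~\ref{correction}.

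\begin{enumerate}
\item[(Y1)] The group $\Lambda_g=\pi_1\cY_g$ acts on $H$ with finite kernel. The images $P_g$ form a parabolic family and contain $-1$ \cite[\S\S3.2--3.4]{FM}.
\item[(Y2)] In degrees $2\le b\le2n-2$, the rational homotopy of the fibre of $\cY_g\to\cS_g$ lies in degrees $n-1$ and $2n-2$. As $\Lambda_g$-modules, these two groups have finite filtrations by subquotients of sums of modules $H_Y^{\otimes q}$, with $q\in\{1,3\}$ and $q\in\{2,4\}$ respectively.
\item[(Y3)] The spaces $\cY_\infty^+$ and $\cS_\infty^+$ are $H$-spaces. For $2\le k\le2n-2$, the map $\pi^\Q_{k+1}\cY_\infty^+\to\pi^\Q_{k+1}\cS_\infty^+$ is isomorphic to $\pi_k^\Q\mathrm{BC}(M)\to\pi_k^\Q\BDiff_\partial^{\mathrm{sfr}}(M)$ \cite[\S\S6.1--6.2]{FM}.
\end{enumerate}

For (Y2), compare with block embeddings. The pseudoisotopy part is described in \cite[\S5.1]{FM} and gives $q=1,2$. By \cite[\S\S2.1, 2.3]{FM}, $\pi_b^\Q$ of the block part embeds in $H_Y\otimes_\pi\pi^\Q_{b+n}(Y_g)$, which gives $q=3,4$.

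\begin{prop}\label{pair}
There is a map
\[\pi_{k+1}^\Q\cY_\infty^+\longrightarrow\bigl(K_{k+1}(\Z[\pi])\otimes\Q\bigr)\oplus H_k(\sV)\]
that is bijective for $2\le k\le2n-3$ and surjective for $k=2n-2$. For $k=2n-3,2n-2$ we have $\pi^\Q_{k+1}\cS_\infty^+\cong H_k(\sV)$, and restriction to $\cS_\infty^+$ corresponds to the second component.
\end{prop}

\begin{proof}
Take $g\ge8$. Let $\cS'_g$ and $\cE'_g$ be the pullbacks of $\cS_g$ and $\cE_g$ along $B\Lambda_g\to B\pi_1\cS_g$. By Corollary~\ref{conn}, the twisted homology of $\cS_g'$ agrees with that of $\Lambda_g$ in degrees $a\le n-1$. The element $-1$ is central modulo a finite subgroup. So in these degrees the homology vanishes for every module with a finite filtration on whose quotients $-1$ acts by $-1$.

The fibre $F$ of $\cY_g\to\cS'_g$ is that of the map of universal covers. It is connected and nilpotent, and $\pi_1F$ is torsion by Corollary~\ref{conn}. By (Y2), its reduced homology in degrees at most $2n-2$ lies in degrees $n-1$ and $2n-2$. The previous paragraph gives $H_a(\cS_g';H_{n-1}F)=0$ for $a\le n-1$.

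The module $H_{2n-2}F$ is filtered by subquotients of sums of modules $H_Y^{\otimes q}$ with $2\le q\le6$. Restricted to $\mathrm{SL}_g(\Z)$, such a sum is a sum of copies of $(\Q^g)^{\otimes q}$. This is semisimple and has no invariants, as $0<q<g$. So $H_0(\cS_g';H_{2n-2}F)=0$. By the Serre spectral sequence, $H_j(\cY_g)\to H_j(\cS'_g)$ is bijective for $j\le2n-2$ and surjective for $j=2n-1$.

The fibre of $\cE'_g\to\cS_g'$ is $\Map_{\partial_0}(X_g,\mathrm O/\mathrm O(2n))$. Its reduced rational homology below degree $2n$ is $H^\vee$ in degree $n$, on which $-1$ acts by $-1$. So this map is a homology isomorphism in degrees at most $2n-1$. The same holds for $\cE_g\to\cS_g$.

By Theorems~\ref{model} and~\ref{homology} and Proposition~\ref{twisted}, the homology coalgebra of $\cE'_\infty$ is that of $B\GL_\infty(\Z[\pi])^+\times K(\sV[1])$. Thus, through degree $2n-1$, we have a map of cofree coalgebras from $H_*(\cY_\infty)$ to this one. It is bijective below the top degree and surjective in it, so the same is true on primitives. This is the first claim. The second follows from the compatibility in Theorem~\ref{homology}, because \eqref{Ltheory} vanishes in degrees $2n-2$ and $2n-1$.
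\end{proof}

\section{Proofs of the main theorems}\label{s6}

\subsection{Theorems \ref{A} and \ref{C}: removing the framing}

A graph in $\GC_d^\pi$ with first Betti number $r+1$ has $1\le v\le2r$ vertices and degree $r(d-1)-v$. In particular, $H_k(\sV)=0$ for $k\le d-4$.

The block diffeomorphism group of $M$ has finite homotopy groups \cite[\S6.7]{FM}, and $\pi_0$ of its concordance space is torsion \cite{HW}. So $\pi_1\BDiff_\partial(M)$ is torsion, which settles $k=1$. For $k\ge2$ we use the fibre sequence
\[\Map_\partial(M,\SO(d))\longrightarrow\BDiff^\fr_\partial(M)\longrightarrow\BDiff_\partial(M).\]
For $j\ge1$, the group $\pi_j$ of the fibre is $\pi_{j+d}\SO(d)$, with an extra summand $\pi_{j+d-1}\SO(d)$ when $\pi=\Z$. Rationally it injects into $\pi_j\Map_\partial(M,\SO)$. Block diffeomorphisms act on stable framings, so the connecting map into the latter group factors through a finite group. Hence $\pi_k^\Q\BDiff_\partial(M)$ is the quotient of the group in Corollary~\ref{framed} by $\pi_k^\Q\Map_\partial(M,\SO(d))$.

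In degrees at least $d$, the rational homotopy of $\SO(d)$ is one-dimensional in the degrees $4i-1\le2d-5$ and zero otherwise. So $\pi^\Q_k\Map_\partial(M,\SO(d))$ vanishes for $k\ge d-3$. For $k\le d-4$ it has the same dimension as $\operatorname{Prim}H_{k+1}(\Gamma_\infty)$, by \eqref{Ltheory}. The quotient is therefore zero for $k\le d-4$, and is the whole group for $k\ge d-3$. Substituting \eqref{Ltheory} and $\sV=\GC_d^\pi\otimes H_*(\pi)$ gives both theorems. \qed

\subsection{Corollary \ref{B}: some graph homology}

The differential preserves the first Betti number $r+1$, and the corresponding summand lies in degrees $r(d-3)$ through $r(d-1)-1$.

For $r=1$ the graphs are the figure eight, the dumbbell and the theta graph. Exactly one splitting of the figure eight gives the dumbbell. The two graphs have the same automorphisms, acting in the same way on $H^1$ and on edge orderings. So this component of the differential is bijective, and the homology for $r=1$ lies in degree $d-3$. This proves (ii).

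For (i), we show that the space of trivalent graphs with first Betti number $r+1$, modulo boundaries, is infinite-dimensional. By \cite{CV}, an ordering of the edges of a trivalent graph $G$ up to sign is equivalent to cyclic orders at the vertices together with an orientation of $H_1(G)$, again up to an overall sign. In these terms the boundaries are the IHX relations.

Expand $G$ as the signed sum of its ribbon structures. In an IHX relation the terms cancel in pairs, the two members of a pair having the same thickening. Keep only the thickenings of genus zero. For these, an orientation of $H_1(G)$ is the same as an ordering, up to sign, of the boundary circles $c_0,\dots,c_{r+1}$. Assign to such a thickening the element
\[[\varphi(c_0)]\wedge\dots\wedge[\varphi(c_{r+1})]\in\Lambda^{r+2}\Q[\Z].\]
The resulting linear map vanishes on boundaries.

Take $G$ to be the theta graph for $r=1$, the tetrahedron for $r=2$, and a prism for $r\ge3$. By Whitney's theorem, it has exactly two planar ribbon structures, which are mirror images. The values $a_i=\varphi(c_i)$ can be any integers with sum zero, and the image of $(G,o,\varphi)$ is $\pm\bigwedge_i[a_i]\pm\bigwedge_i[-a_i]$. These elements span an infinite-dimensional space. So $H_{r(d-3)}(\GC^\Z_d)$ is infinite-dimensional, and (i) follows from Theorem~\ref{A}. \qed

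\subsection{Corollary \ref{D}: homeomorphisms and long knots}

Put $T=S^1\times D^{d-1}$. For $k\ge2$ there are splittings
\begin{align*}
\pi_k\BDiff_\partial(T)&\cong\pi_k\BDiff_\partial(D^d)\oplus\pi_{k-1}\BDiff_\partial(D^d)\oplus\pi_k\mathrm{BHomeo}_\partial(T),\\
\pi_k\BDiff_\partial(T)&\cong\pi_k\BDiff_\partial(D^d)\oplus\pi_k\Emb_\partial(D^{d-2},D^d).
\end{align*}
The first is due to Burghelea, Lashof and Rothenberg \cite{BLR}; see \cite[\S6.6]{FM}. The second comes from isotopy extension \cite[\S6.8]{FM}, whose fibre sequence is split by a disc in $T$. The groups in Theorem~\ref{C} are finite-dimensional, so they can be cancelled from Theorem~\ref{A}. \qed

\subsection{Theorem \ref{E}: odd-dimensional solid tori}

Write the odd dimension as $2n+1$, and let $M=S^1\times D^{2n-1}$. For $k=2n-3,2n-2$, the map $\BDiff^{\mathrm{sfr}}_\partial(M)\to\BDiff_\partial(M)$ is an isomorphism on $\pi_k^\Q$. Indeed, the connecting maps vanish rationally as above, and $\pi_k^\Q\Map_\partial(M,\SO)=0$ in these degrees.

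By (Y3) and Proposition~\ref{pair}, the restriction map
\[\pi_k^\Q\mathrm{BC}(M)\longrightarrow\pi_k^\Q\BDiff_\partial(M)\]
is therefore surjective in these two degrees, and for $k=2n-3$ its kernel is $K_{k+1}(\Z[\Z])\otimes\Q$. For $2\le k\le2n-4$, its target vanishes by Theorem~\ref{A} and its source is $K_{k+1}(\Z[\Z])\otimes\Q$. The long exact sequence of
\[\mathrm{Diff}_\partial(S^1\times D^{2n})\longrightarrow\mathrm C(M)\longrightarrow\mathrm{Diff}_\partial(M)\]
now gives the theorem for $2\le k\le2n-3$. \qed

\end{document}
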